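\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Quantum Shortest Paths with Negative Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantum complexity of single-source shortest paths in directed graphs with arbitrary real edge weights. We give an algorithm that makes $\tilde O(\sqrt{mn})$ queries, matching the lower bound of D\"urr, Heiligman, H\o yer, and Mhalla up to logarithmic factors. The best previous algorithm, due to Ashvinkumar et al.\ (ESA 2024), makes $m^{1/2}n^{1/2+o(1)}$ queries and needs polynomially bounded integer weights. Our main tool is a recursion that halves the number of negative edges by jumping directly to the scale at which the graph falls apart.
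\end{abstract}

\section{Introduction}

A quantum algorithm can compute shortest paths without reading most of the graph. For non-negative weights, D\"urr, Heiligman, H\o yer, and Mhalla~\cite{DHHM06} showed that $\tilde O(\sqrt{mn})$ queries to the adjacency arrays suffice\footnote{The notation $\tilde O(\cdot)$ hides powers of $\log n$ only. In particular, it hides no dependence on the weights.} and that $\Omega(\sqrt{mn})$ are necessary. For negative weights, Ashvinkumar et al.~\cite{ABC24} adapted the scaling algorithm of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22} and obtained $m^{1/2}n^{1/2+o(1)}$ queries on polynomially bounded integers. Scaling handles the weights one bit at a time, so it gives no bound for general real weights. In the classical setting, real weights have seen rapid progress. Fineman~\cite{Fin24} was the first to beat the $O(mn)$ time of Bellman-Ford, and after the improvements of~\cite{HJQ25,HJQ26}, algorithms based on shortcutting reached $\tilde O(n^{2.5})$~\cite{LLRZ25}, then $n^{2+o(1)}$~\cite{LLZ26,KS26}, and most recently $m^{1+o(1)}$~\cite{HLLZ26}. These algorithms work with an explicit copy of the graph. To our knowledge, no quantum algorithm for real weights was known to beat the trivial bound of $O(m)$ queries.

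In this paper, we show that negative real weights cost a quantum algorithm only a polylogarithmic factor more than non-negative ones. Our algorithm adds no shortcut edges and stores only $\tilde O(n)$ numbers. It touches the input through Dijkstra searches and rounds of edge relaxation, both of which admit a Grover speedup.

\begin{theorem}\label{thm:main}
There is a quantum algorithm that, given a real-weighted directed graph and a source, returns either a negative cycle or a shortest path tree with high probability. It makes $\tilde O(\sqrt{mn})$ queries to the adjacency arrays, or $\tilde O(n^{3/2})$ queries to the adjacency matrix. With quantum random access to classical memory, the same bounds hold for its running time.
\end{theorem}

Both bounds are optimal up to logarithmic factors~\cite{DHHM06}. Even on polynomially bounded integers, \Cref{thm:main} replaces the $(\log n)^{O(\sqrt{\log n})}$ overhead of~\cite{ABC24} by a polylogarithmic one. It also determines the complexity of the decision problem in the matrix model.

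\begin{theorem}\label{thm:cycle}
Deciding whether a real-weighted directed graph has a negative cycle has bounded-error quantum query complexity $\tilde\Theta(n^{3/2})$ in the adjacency matrix model.
\end{theorem}

We have not tried to minimize the number of logarithmic factors.

\subsection{Our Techniques}

Suppose that there is no negative cycle and that all weights are at least $-\sigma$. Scaling finds a reweighting under which all weights are at least $-\sigma/2$. After $\mathrm{polylog}(n)$ such steps, the weights are at least $-\varepsilon$ for some much smaller $\varepsilon$, and only the \emph{tight} edges, those of weight at most $n\varepsilon$, can lie on a path of non-positive weight. If the tight edges form a graph that can be cut into small pieces, then we can recurse on the pieces. The trouble with real weights is that the tight graph may stay well connected for an unbounded number of scaling steps.

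Our first idea is to compute in advance the scale at which it falls apart. For a vertex $c$, measure the roundtrip distance from $c$ to each vertex, allowing only polylogarithmically many negative edges. Let $\theta(c)$ be the radius at which this roundtrip ball captures a sixth of the graph. Roundtrip distances do not change under reweighting. We sample a few vertices and keep the one with the smallest value $\theta=\theta(c)$, so that most vertices have a value at least as large. At scales well below $\theta$, no large part of the tight graph can be connected through few negative edges. Therefore, it can be cut by deleting a small fraction of the negative edges. This use of a sample to certify a rank is similar to the betweenness reduction of~\cite{Fin24,LLRZ25}.

It remains to reach scale $\theta$ without passing through all the scales above it. On the ball $I$ around $c$, the distances from $c$ already form a potential with error $\theta$. The complement of $I$ is a smaller graph, which we solve recursively, and one Dijkstra search then extends the potential to it without increasing the error. From here, a few scaling steps take us below $\theta$.

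As described, this recursion is too slow, because a vertex outside $I$ is solved once before scaling and once more inside its piece. Our second idea is to enlarge $I$ until it stops growing, simultaneously in the radius and in the number of negative edges allowed. We then show that the tight graph can be cut so that every piece either avoids $I$, in which case it has already been solved, or lies in a ball only slightly larger than $I$. The recursive calls are then almost disjoint. The deleted edges, at most half of all negative edges, are left for the next iteration.

\subsection{Preliminaries}

We assume that $m\ge n$. In the \emph{array model}, the algorithm knows all in-degrees and out-degrees, and a query returns the other endpoint and the weight of the $i$th edge entering or leaving a given vertex. The \emph{matrix model} is the special case $m=n^2$ in which missing edges have infinite weight and are skipped. Each weight occupies one register, and we count arithmetic operations and comparisons at unit cost. We state all bounds in terms of time, which also bounds the number of queries. The algorithm is classical except for its calls to the following routine, which we amplify so that all calls succeed with high probability.

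\begin{fact}[Minima of different types~\cite{DHHM06}]\label{fact:minima}
Suppose that each of $N$ items has a value and a type, both computable in $\tilde O(1)$ time. For any $p\ge1$, in $\tilde O(\sqrt{pN}+p)$ time, a quantum algorithm finds $p$ types whose minimum values are smallest, together with an item attaining each of these minima. If there are fewer than $p$ types, then it finds all of them.
\end{fact}

A \emph{potential} $\phi:V\to\mathbb R$ changes the weight of the edge $(u,v)$ to $w_\phi(u,v)=w(u,v)+\phi(u)-\phi(v)$. It is \emph{feasible} for a graph if $w_\phi\ge0$ on all of its edges. Given a feasible potential, shortest paths reduce to Dijkstra's algorithm~\cite{Joh77}. A \emph{path} is always simple, while a \emph{walk} need not be.

We first apply a standard transformation~\cite{Fin24,LLRZ25} to make the negative edges sparse. For each vertex $v$, find the minimum $a_v$ of $0$ and the weights of its outgoing edges. By \Cref{fact:minima} and Cauchy-Schwarz, this takes $\tilde O(\sqrt{mn})$ time in total. Replace $v$ by an edge $(v^-,v^+)$ of weight $a_v$, and replace each edge $(u,v)$ by an edge $(u^+,v^-)$ of weight $w(u,v)-a_u\ge0$. This preserves cycle weights and the distances between the vertices $v^-$, and a query to the new graph costs at most one query to the old one. From now on, $G=(V,E)$, $n$, and $m$ refer to the new graph. It has no self-loops, and its negative edges are known explicitly and have distinct tails.

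Let $k\ge1$ be the number of negative edges and let $\Delta=\lceil m/n\rceil$. We give each vertex a \emph{mass}
\[ \mu(v)=1+\lfloor\deg(v)/\Delta\rfloor+\begin{cases}\lceil n/k\rceil&\text{if $v$ is the tail of a negative edge,}\\0&\text{otherwise,}\end{cases} \]
where $\deg(v)$ counts the edges of $G$ at $v$ in both directions. Then $\mu(V)\le5n$. Each set $X\subseteq V$ has at most $\mu(X)$ vertices, has total degree at most $\Delta\mu(X)$, and contains the tails of at most $\mu(X)k/n$ negative edges. Define
\[ T(X)=\sqrt\Delta\cdot\mu(X),\qquad\text{so that}\qquad T(V)=O(\sqrt{mn}). \]
Throughout, $L=O(\log n)$ is the smallest integer with $(12/11)^L>10n^2$.

Every graph below is an \emph{implicit} subgraph of $G$. That is, whether an edge is present, and its current weight or length, can be computed in $\tilde O(1)$ time from the result of a query and from tables indexed by its endpoints. In an implicit subgraph on $X$, we can find the best incoming edge of every vertex, and hence relax all edges once, in $\tilde O(T(X))$ time by \Cref{fact:minima}. We also need a version of the quantum Dijkstra algorithm of~\cite{DHHM06} that can be stopped early.

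\begin{lemma}\label{lem:dijkstra}
Consider an implicit subgraph with non-negative lengths, or its reverse, and a list of $q$ sources with initial labels. Dijkstra's algorithm can be implemented so that, whenever $S$ is the set of vertices settled so far, the total time spent up to identifying the next vertex is $\tilde O(q+T(S))$.
\end{lemma}
\begin{proof}
Keep the settled vertices in blocks whose sizes are distinct powers of two, merging blocks of equal size as in a binary counter. When a block $P$ of size $p$ is formed, apply \Cref{fact:minima} to the edges from $P$ to unsettled vertices. The type of an edge is its head, and its value is its length plus the label of its tail. This gives the $p$ best heads for $P$ in time $\tilde O(\sqrt{p\cdot\Delta\mu(P)}+p)=\tilde O(T(P))$.

The block is merged once $p$ more vertices are settled. Until then, at most $p-1$ of its candidates have been settled, so its list contains a best edge from $P$ to an unsettled vertex if any such edge exists. The next vertex is therefore the best unsettled one among the sources and the lists. Each vertex belongs to $O(\log n)$ blocks over time, which proves the bound.
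\end{proof}

For non-negative lengths, let $B^+(S,r)$ be the set of vertices at distance at most $r$ from $S$, and let $B^-(S,r)$ be the set of vertices at distance at most $r$ to $S$.

\section{Implicit Scaling}

In this section, we show that one scaling step takes $\tilde O(T(X))$ time. The algorithm is the padded decomposition algorithm of Li~\cite{Li25}; see also the independent work of Haeupler, Jiang, and Saranurak~\cite{HJS25}. We reorganize it into two routines that \Cref{sec:neutralize} uses again, and we include proofs since the algorithm must run in sublinear time.

The first routine either finds two large sets that are far apart or finds a vertex that is close to most of the graph.

\begin{lemma}[Splitting]\label{lem:split}
Consider an implicit subgraph on $X\ne\emptyset$ with non-negative lengths, and let $r>0$. In $\tilde O(T(X))$ time, we can find one of the following:
\begin{enumerate}
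\item Sets $S,S'\subseteq X$, each of mass at least $\mu(X)/12$, such that the distance from $S$ to $S'$ exceeds $r$.\label{item:far}
\item A vertex $c$ such that $B^+(c,Lr)\cap B^-(c,Lr)$ has mass more than $\mu(X)/3$.\label{item:near}
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $U^+=U^-=\emptyset$. While both sets have mass less than $\mu(X)/8$, pick a vertex $c$ in neither of them, and run a forward search from $c$ avoiding $U^+$ and a backward search from $c$ avoiding $U^-$. In each search, let $B_i$ be the ball of radius $ir$, and stop at the first $i$ with $\mu(B_{i+1})\le2\mu(B_i)$. Since $2^{L-1}>\mu(V)$, we have $i+1\le L$. The search \emph{succeeds} if $\mu(B_{i+1})\le\frac23\mu(X)$.

Run both searches with a doubling time budget until one succeeds or both have failed. If both fail, then $B^+(c,Lr)$ and $B^-(c,Lr)$ each have mass more than $\frac23\mu(X)$, which gives outcome~(\ref{item:near}). Otherwise, add the ball $B_i$ of the successful search to the corresponding set $U^\pm$. By \Cref{lem:dijkstra}, this iteration takes $\tilde O(T(B_{i+1}))=\tilde O(T(B_i))$ time. The balls added to each set are disjoint, so the total time is $\tilde O(T(X))$.

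Suppose that the loop ends with $\mu(U^+)\ge\mu(X)/8$; the other case is symmetric. Consider a path of length at most $r$ that starts in $U^+$, and let $B_i$ be the earliest added ball that it meets. The path avoids all earlier balls, so its endpoint lies in the corresponding $B_{i+1}$. Thus, $B^+(U^+,r)$ is covered by the enlarged balls. The last of them has mass at most $\frac23\mu(X)$, and the others have total mass at most $2\cdot\mu(X)/8$. It follows that $\mu(B^+(U^+,r))\le\frac{11}{12}\mu(X)$, and we return $S=U^+$ and $S'=X\setminus B^+(U^+,r)$.
\end{proof}

The second routine combines feasible potentials, in the manner of the Bellman-Ford/Dijkstra hybrid~\cite{DI17}.

\begin{lemma}[Merging]\label{lem:merge}
Let $K$ be an implicit subgraph on $X=X_1\cup\cdots\cup X_q$ with $q\le4$ and no negative cycle, and suppose that we have a feasible potential for each $K[X_i]$. Given labels $p:X\to\mathbb R$, define
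\[ p^*(v)=\min_{u\in X}\big(p(u)+d_K(u,v)\big). \]
Suppose that each $p^*(v)$ is attained by a path whose vertex sequence can be divided into at most $t$ segments, each contained in some $X_i$. Then we can compute $p^*$, which is a feasible potential for $K$, in $\tilde O(t\cdot T(X))$ time.
\end{lemma}
\begin{proof}
Start from the labels $p$ and perform $t$ rounds. In each round, propagate the current labels within each $K[X_i]$ by Dijkstra's algorithm, using its feasible potential, and then relax all edges of $K$. Labels never fall below $p^*$. Along an optimal path, round $j$ carries the correct label across the $j$th segment and the edge that follows it. Feasibility of $p^*$ is the triangle inequality.
\end{proof}

\begin{lemma}[Scaling]\label{lem:scale}
Let $K$ be an implicit subgraph on $X$ with no negative cycle and with weights $w\ge-2\delta$, where $\delta>0$. In $\tilde O(T(X))$ time, we can find a potential $\phi:X\to[-n\delta,0]$ with $w_\phi\ge-\delta$.
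\end{lemma}
\begin{proof}
Let $w'=w+\delta$ and $\ell=\max\{w',0\}$. A recursive call receives a pair $(Y,D)$ such that every path in $K[Y]$ has $w$-weight at least $-D$. It returns, for each $v\in Y$, the minimum $w'$-weight of a path in $K[Y]$ ending at $v$. These values form a feasible potential for $w'$ and lie in $[-n\delta,0]$, so the call $(X,2n\delta)$ proves the lemma. If $Y=\emptyset$ or $D\le\delta$, then $w'\ge0$ on $K[Y]$ and we return zero.

Otherwise, apply \Cref{lem:split} to $K[Y]$ with lengths $\ell$ and $r=D/(8L)$. For $0\le j\le L$, define
\[ Y_j=B^+(S,jr/L)\qquad\text{or}\qquad Y_j=B^+(c,Lr+jr/L)\cap B^-(c,Lr+jr/L) \]
in outcomes~(\ref{item:far}) and~(\ref{item:near}), respectively. Choose $j<L$ with $\mu(Y_{j+1}\setminus Y_j)\le\mu(Y)/L$. The first recursive call is $(Y\setminus Y_j,D)$, whose set has mass at most $\frac{11}{12}\mu(Y)$. In outcome~(\ref{item:far}), the second call is $(Y_{j+1},D)$, whose set avoids $S'$ and hence also has mass at most $\frac{11}{12}\mu(Y)$. In outcome~(\ref{item:near}), the second call is $(Y_{j+1},D/2)$. This call is valid because any two vertices of $Y_{j+1}$ are joined through $c$ by a walk of $w$-weight at most $2(L+1)r\le D/2$, and $K$ has no negative cycle.

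We combine the two results by \Cref{lem:merge} with weights $w'$ and zero labels. An optimal path $P$ has $w'(P)\le0$, so it has at most $-w(P)/\delta\le D/\delta$ edges. Since $\ell\le w'+\delta$, we get $\ell(P)\le D$. We can therefore divide the vertex sequence of $P$ greedily into at most $1+8L^2$ subpaths of length at most $r/L$. Each subpath stays in $Y_{j+1}$ between its first and last visits to $Y_j$, and it lies in $Y\setminus Y_j$ before and after. So $t=3(1+8L^2)$ suffices.

The product $\mu(Y)D$ starts at no more than $10n^2\delta$ and shrinks by a factor of at least $12/11$ in each call, so the depth is at most $L$. The total mass grows by a factor of at most $1+1/L$ per level. Each level thus has mass $O(\mu(X))$, and the time bound follows.
\end{proof}

Applying \Cref{lem:scale} with $\delta=\sigma/2,\sigma/4,\ldots$ and adding up the potentials gives the following.

\begin{corollary}\label{cor:scale}
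Let $K$ be an implicit subgraph on $X$ with no negative cycle and with weights $w\ge-\sigma$, and let $0<\varepsilon\le\sigma/2$. In $\tilde O(T(X)\log(\sigma/\varepsilon))$ time, we can find a potential $\psi:X\to[-n\sigma,0]$ with $w_\psi\ge-\varepsilon$.
\end{corollary}

\section{Iterative Neutralization}\label{sec:neutralize}

We now remove the dependence on the range of the weights. This section is devoted to the following theorem.

\begin{theorem}\label{thm:halve}
Suppose that $G$ has no negative cycle and has $k$ negative edges, with distinct tails. In $\tilde O(\sqrt{mn})$ time, with high probability, we can find a set $F$ of at most $k/2$ negative edges and a feasible potential for $G-F$.
\end{theorem}

Let us first see why this is enough. After reweighting by the potential of \Cref{thm:halve}, only edges of $F$ can be negative. We recompute the masses and repeat. After $O(\log n)$ iterations no negative edge remains, and the sum of the potentials is feasible for $G$. One application of \Cref{lem:dijkstra} then gives the shortest path tree. This proves \Cref{thm:main} for graphs without negative cycles, and \Cref{sec:cycles} handles the other case.

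We prove \Cref{thm:halve} by a recursive algorithm. Given $X\subseteq V$, it \emph{deletes} some negative edges of $G[X]$ and returns them, along with a feasible potential for the rest of $G[X]$. Each call starts from the full induced subgraph $G[X]$, and the edges deleted by a recursive call also count as deleted by its parent. In this section, \emph{negative edge} always refers to the weights $w$ at the start of the iteration.

Let $H=90L$ and $h_0=2LH$. Let $d^h(u,v)$ be the minimum weight of a walk from $u$ to $v$ in $G[X]$ with at most $h$ negative edges, and define the roundtrip distance
\[ \rho^h(u,v)=d^h(u,v)+d^h(v,u)\ \ge\ 0. \]
For a fixed $u$, we can compute $d^h(u,\cdot)$ and $d^h(\cdot,u)$ in $\tilde O(h\cdot T(X))$ time, by alternating Dijkstra's algorithm on the non-negative edges with relaxations of the negative edges. Let $\theta(u)\in[0,\infty]$ be the smallest value such that
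\[ \mu\big(\{v\in X:\rho^{h_0}(u,v)\le\theta(u)\}\big)\ge\mu(X)/6. \]

We will cut subgraphs of $G[X]$ using \emph{hop lengths}, which are $1$ on negative edges and $0$ on all other edges. An edge leaving the ball $B^+(S,i)$ must be negative, and its tail must be at distance exactly $i$ from $S$. Hence, for some integer $0\le i<H$, at most a $1/H$ fraction of the negative edges of $G[X]$ leave $B^+(S,i)$. To \emph{cut an out-ball around $S$} means to find such a ball and delete the edges of the subgraph that leave it. Cutting an in-ball is symmetric, and deletes the edges that enter it.

\paragraph{The algorithm.} If $X=\emptyset$, there is nothing to do. Otherwise, we perform the following steps.
\begin{enumerate}
\item Sample $\Theta(\log n)$ vertices of $X$ with probability proportional to mass. Let $c$ be the sample with the smallest value $\theta=\theta(c)$. If $\theta=\infty$, then set $Z=G[X]$, $A=B=C=X$, and $\pi=\psi=0$, and go to step~(\ref{step:split}).\label{step:sample}

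\item For $0\le j\le L$, define the nested sets
\[ I_j=\{v\in X:\rho^{h_0+jH}(c,v)\le(4n)^j\theta\}. \]
Choose $j<L$ with $\mu(I_{j+1}\setminus I_j)\le\mu(X)/L$. Write $I=I_j$, $I^+=I_{j+1}$, $h=h_0+jH$, and $\sigma=(4n)^j\theta$.\label{step:ball}

\item Recurse on $X\setminus I$, and let $K$ be $G[X]$ without the edges deleted by this call. Use \Cref{lem:extend} below to extend the values $\pi(v)=d^h(c,v)$ on $I$ to a potential $\pi$ on $X$ with $w_\pi\ge-\sigma$ on $K$. If $\theta=0$, then return $\pi$.\label{step:outside}

\item Let $\varepsilon=\theta/(5n^2)$. Apply \Cref{cor:scale} to $K$ with weights $w_\pi$, obtaining $\psi:X\to[-n\sigma,0]$ with $w_{\pi+\psi}\ge-\varepsilon$ on $K$. Let $Z$ be the subgraph of \emph{tight} edges, which are the edges $e$ of $K$ with $w_{\pi+\psi}(e)\le n\varepsilon$.\label{step:scale}

\item In $Z$, cut an out-ball $A$ around $I$ and an in-ball $B$ around $I$. Let $C=A\cap B$.\label{step:cut}

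\item If $\mu(C)\le\mu(X)/2$, then set $C_1=C$ and $C_2=\emptyset$. Otherwise, apply \Cref{lem:split} to $Z[C]$ with hop lengths and $r=H$. If the outcome is~(\ref{item:near}), then abort. If not, cut an out-ball $C_2$ around $S$ in $Z[C]$, and set $C_1=C\setminus C_2$.\label{step:split}

\item Recurse on $C_1$ and $C_2$. Apply \Cref{lem:merge} to $G[X]$ without all deleted edges, with the parts
\[ X\setminus A,\quad C_1,\quad C_2,\quad A\setminus B, \]
the labels $\pi+\psi$, and $t=4$. Return the result.\label{step:merge}
\end{enumerate}

We start with the lemma used in step~(\ref{step:outside}). It allows the algorithm to skip all scales above $\sigma$.

\begin{lemma}\label{lem:extend}
Given a feasible potential for $K[X\setminus I]$, in $\tilde O(T(X))$ time we can extend $\pi$ from $I$ to $X$ so that $w_\pi\ge-\sigma$ on all edges of $K$.
\end{lemma}
\begin{proof}
Let $-W$ be the smallest weight in $G$, and let $\Gamma=nW+\max_{u\in I}\pi(u)$. For $x\notin I$, let $p(x)$ be the minimum of $\Gamma$ and the values $\pi(u)+w(u,x)$ over all edges $(u,x)$ of $K$ with $u\in I$. For $v\notin I$, set
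\[ \pi(v)=\min_{x\in X\setminus I}\big(p(x)+d_{K[X\setminus I]}(x,v)\big). \]
This takes one round of relaxation and one Dijkstra search. Every edge whose head is outside $I$ now has $w_\pi\ge0$.

Consider an edge $(v,u)$ with $u\in I$. If $v\notin I$ and $\pi(v)$ is attained from a vertex $x$ with $p(x)=\Gamma$, then $\pi(v)+w(v,u)\ge\Gamma-nW\ge\pi(u)$. In all other cases, $\pi(v)$ is the weight of a walk from $c$ to $v$ in $G[X]$. Since there is no negative cycle and $u\in I$, we have
\[ \pi(v)+w(v,u)+d^h(u,c)\ge0\qquad\text{and}\qquad\pi(u)+d^h(u,c)\le\sigma. \]
Subtracting gives $w_\pi(v,u)\ge-\sigma$.
\end{proof}

If $\theta=0$, then $\sigma=0$, so the potential returned in step~(\ref{step:outside}) is feasible. If $0<\theta<\infty$, then the definition of tight edges implies that
\begin{equation}\label{eq:tight}
w_{\pi+\psi}(P)\le n^2\varepsilon=\theta/5\qquad\text{for every path $P$ in $Z$.}
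\end{equation}
The next lemma uses this to show that $C$ has little overlap with the set $X\setminus I$, on which we have already recursed.

\begin{lemma}\label{lem:core}
If $0<\theta<\infty$, then $I\subseteq C\subseteq I^+$.
\end{lemma}
\begin{proof}
The first inclusion is immediate. Let $v\in C$. There are paths $P$ and $P'$ in $Z$, from some $u\in I$ to $v$ and from $v$ to some $u'\in I$, each with fewer than $H$ negative edges. Therefore,
\begin{align*}
d^{h+H}(c,v)&\le\pi(u)+w(P),\\
d^{h+H}(v,c)&\le w(P')+d^h(u',c)\le w(P')+\sigma-\pi(u').
\end{align*}
Adding the two inequalities and applying \eqref{eq:tight},
\begin{align*}
\rho^{h+H}(c,v)&\le\sigma+w_\pi(P)+w_\pi(P')\\
&=\sigma+w_{\pi+\psi}(P)+w_{\pi+\psi}(P')-\psi(u)+\psi(u')\\
&\le\sigma+2\theta/5+n\sigma\ \le\ 4n\sigma.
\end{align*}
This is the condition for $v\in I^+$.
\end{proof}

We now show that the tight graph does fall apart at scale $\varepsilon$. This is the only place where we use the choice of $c$.

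\begin{lemma}\label{lem:no-abort}
With high probability, step~(\ref{step:split}) does not abort.
\end{lemma}
\begin{proof}
Let $\theta^*$ be the smallest value for which $\{u\in X:\theta(u)\le\theta^*\}$ has mass at least $\mu(X)/6$. With high probability, some sample lies in this set. Then $\theta\le\theta^*$, and so
\begin{equation}\label{eq:rank}
\mu\big(\{u\in X:\theta(u)<\theta\}\big)<\mu(X)/6.
\end{equation}

Suppose that \Cref{lem:split} returns outcome~(\ref{item:near}) with a vertex $c'$. Let $Q$ be the intersection of its two balls, so that $\mu(Q)>\mu(C)/3>\mu(X)/6$. For any $u,v\in Q$, there is a closed walk $u\leadsto c'\leadsto v\leadsto c'\leadsto u$ made of four paths in $Z$, each with at most $LH$ negative edges. If $\theta$ is finite, then \eqref{eq:tight} bounds the weight of this walk by $4\theta/5<\theta$, since potentials cancel on a closed walk. If $\theta=\infty$, then its weight is trivially less than $\theta$. In both cases, $\rho^{h_0}(u,v)<\theta$. It follows that $\theta(u)<\theta$ for all $u\in Q$, which contradicts \eqref{eq:rank}.
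\end{proof}

\begin{lemma}\label{lem:correct}
The conditions of \Cref{lem:merge} hold in step~(\ref{step:merge}).
\end{lemma}
\begin{proof}
The four parts partition $X$. The recursive calls in step~(\ref{step:merge}) give feasible potentials for $C_1$ and $C_2$. If $\theta=\infty$, then the other two parts are empty. Otherwise, they are subsets of $X\setminus I$ by \Cref{lem:core}, so the potential from the call in step~(\ref{step:outside}) is feasible for both. Deleting more edges does not affect feasibility.

Next, no remaining edge of $Z$ goes from a part to an earlier part in the listed order. Such an edge would leave $A$, enter $B$, or go from $C_2$ to $C_1$, and these edges were deleted in steps~(\ref{step:cut}) and~(\ref{step:split}). So every remaining path in $Z$ consists of at most four segments, one in each part.

It suffices to show that every optimal path $P$ in \Cref{lem:merge} lies in $Z$. This is clear if $\theta=\infty$. Otherwise, $P$ is a path in $K$ that is at least as good as the path consisting of its last vertex alone, which means that $w_{\pi+\psi}(P)\le0$. It has fewer than $n$ edges, each with $w_{\pi+\psi}\ge-\varepsilon$, so none of them has $w_{\pi+\psi}>n\varepsilon$.
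\end{proof}

By induction, each call returns a feasible potential for its remaining edges. To finish the proof of \Cref{thm:halve}, we must bound the running time and the number of deleted edges.

\subsection{Bounding the Recursion}

A call on $X$ recurses on at most three sets. The set $X\setminus I$ has mass at most $\frac56\mu(X)$, because $I\supseteq I_0$. If $C$ is not split, then $\mu(C_1)\le\mu(X)/2$. If it is split, then $C_2$ contains $S$ and avoids $S'$, so both $C_1$ and $C_2$ have mass at most $\frac{11}{12}\mu(X)$. Hence, the non-empty calls occupy at most $L$ levels.

If $0<\theta<\infty$, then by \Cref{lem:core} and step~(\ref{step:ball}), the three sets have total mass at most
\[ \mu(X\setminus I)+\mu(I^+)\le(1+1/L)\,\mu(X). \]
If $\theta=0$ or $\theta=\infty$, then the recursive calls are on disjoint sets. Each level therefore has total mass at most $(1+1/L)^L\cdot5n<15n$, and summing over all calls,
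\begin{equation}\label{eq:total}
\sum_X\mu(X)\le15Ln.
\end{equation}

Each call cuts at most three balls itself, and $G[X]$ has at most $\mu(X)k/n$ negative edges. By \eqref{eq:total}, the total number of deleted edges is at most
\[ \sum_X\frac3H\cdot\frac{\mu(X)k}n\le\frac{45Lk}H=\frac k2. \]

Finally, consider the time spent in one call, excluding its recursive calls. Steps~(\ref{step:sample}) and~(\ref{step:ball}) compute distances to and from $O(\log n)$ vertices with $O(LH)$ negative edges. In step~(\ref{step:scale}), we have $\log(\sigma/\varepsilon)=O(L\log n)$, whatever the weights are. The subgraphs $K$ and $Z$ are implicit, since they are specified by $X$, the tables $\pi$ and $\psi$, and the tails of the deleted edges. The other steps make $O(1)$ calls to \Cref{lem:dijkstra,lem:split,lem:merge,lem:extend}. So the call takes $\tilde O(T(X))$ time. By \eqref{eq:total}, the whole recursion takes $\tilde O(\sqrt\Delta\cdot n)=\tilde O(\sqrt{mn})$ time. A union bound over its $\tilde O(n)$ calls completes the proof of \Cref{thm:halve}.

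\section{Negative Cycles and Optimality}\label{sec:cycles}

In this section, we drop the assumption that $G$ has no negative cycle, and we explain why the bounds cannot be improved.

\begin{proof}[Proof of \Cref{thm:main}]
To test a graph for negative cycles, run the algorithm of \Cref{sec:neutralize}, stopping it if it aborts or exceeds its time bound. If it returns a potential, check feasibility with one round of relaxation. With high probability, a graph without negative cycles passes this test. With high probability, a graph with a negative cycle fails it, since it has no feasible potential. If $G$ passes, then we compute the shortest path tree as before.

Suppose that $G$ fails. Let $e_1,\ldots,e_k$ be its negative edges, and let $G_i$ be $G$ without $e_{i+1},\ldots,e_k$. Then $G_0$ has no negative cycle and $G_k=G$ has one. By binary search with $O(\log n)$ tests, we find an index $i$ such that $G_i$ has a negative cycle, along with a feasible potential for $G_{i-1}$. Every negative cycle of $G_i$ uses $e_i$. We use \Cref{lem:dijkstra} to find a shortest path in $G_{i-1}$ from the head of $e_i$ to its tail, and this path forms a negative cycle with $e_i$.
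\end{proof}

The lower bound for shortest paths is Theorem~24 of~\cite{DHHM06}, and it remains valid when the in-arrays are available. Indeed, they show that finding all row minima of an $n\times q$ matrix $M$ takes $\Omega(n\sqrt q)$ queries. For $q\le n$, join a source to $q$ middle vertices by edges of weight $0$, and join the $j$th middle vertex to the $i$th of $n$ sinks by an edge of weight $M_{ij}$. The shortest path tree identifies the row minima. Only the weights are unknown, so each query to this graph costs at most one query to $M$. The graph has $m=\Theta(nq)$ edges, which gives $\Omega(\sqrt{mn})$, and $q=n$ gives $\Omega(n^{3/2})$ in the matrix model.

\begin{proof}[Proof of \Cref{thm:cycle}]
The upper bound follows from \Cref{thm:main}. By the proof of Theorem~23 of~\cite{DHHM06}, it takes $\Omega(n^{3/2})$ matrix queries to distinguish an undirected cycle on $n$ vertices from two disjoint cycles, each of length between $n/3$ and $2n/3$. Given such a graph, orient each edge both ways with weight $0$. Fix a vertex $s$, choose a uniformly random vertex $t$, and add a new vertex $z$ with edges $(t,z)$ of weight $-1$ and $(z,s)$ of weight $0$. The result has a negative cycle exactly when $s$ and $t$ are connected. This always holds for one cycle, and it fails with probability at least $1/3$ for two cycles. So a constant number of negative cycle tests distinguishes the two cases.
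\end{proof}

\end{document}
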